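\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TE}{\mathrm{TE}}
\newcommand{\eps}{\varepsilon}

\title[Multilinear refined decoupling and local smoothing]{Multilinear refined decoupling for surfaces containing lines, and local smoothing for the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a multilinear refined decoupling inequality in all dimensions that applies to hypersurfaces of indefinite curvature and to cones. We deduce that for $n\ge4$ the two-ends Furstenberg conjecture of Wang and Wu implies Sogge's local smoothing conjecture in $\R^{n+1}$. Unconditionally, we obtain the conjectured local smoothing estimate for $n\ge8$ and $p\ge2+\frac{60}{23n-30}$.
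\end{abstract}

\maketitle

\section{Introduction}

Let
\[
e^{it\sqrt{-\Delta}}f(x)=(2\pi)^{-n}\int_{\R^n}e^{i(x\cdot\xi+t|\xi|)}\hat f(\xi)\,d\xi
\]
be the half-wave propagator, whose space-time Fourier transform lives on the light cone. The following problem is due to Sogge \cite{Sog}.

\begin{conjecture}\label{conj:LS}
If $n\ge2$ and $p\ge\frac{2n}{n-1}$, then
\begin{equation}\label{eq:LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[0,1])}\le C\|f\|_{W^{s,p}(\R^n)}\quad\text{for all }s>(n-1)\Big(\frac12-\frac1p\Big)-\frac1p.
\end{equation}
\end{conjecture}

This implies the Bochner--Riesz, restriction and Kakeya conjectures in $\R^n$; see \cite{Tao}. Guth, Wang and Zhang \cite{GWZ} proved it for $n=2$. In every dimension, decoupling \cite{Wol,BD} gives $p\ge2+\frac4{n-1}$. Gan, He, Li and Wu \cite{GHLW} reached $p\ge2+\frac8{3n}+O(n^{-2})$, the best range for large $n$ known to us. The constant $\frac83$ is a natural barrier: on general manifolds the analogue of \eqref{eq:LS} fails for $p<2+\frac8{3n-2}$ \cite{MS}.

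For the restriction problem on positively curved surfaces, Wang and Wu \cite{WW} reduced everything to an incidence inequality for tubes. A \emph{shading} assigns to each $\delta$-tube $T$ a union $Y(T)\subset T$ of $\delta$-balls. It is \emph{$\lambda$-dense} if $|Y(T)|\ge\lambda|T|$, and \emph{$(\eps_1,\eps_2)$-two-ends} if each subtube of length $\delta^{\eps_1}$ contains at most a fraction $\delta^{\eps_2}$ of $Y(T)$.

\begin{definition}
We say that $\TE(b)$ holds in $\R^{n+1}$ if there is $C_0$ with the following property. For $0<\eps_2<\eps_1<1$ and all sufficiently small $\delta$, every family of $\delta$-tubes with $\delta$-separated directions and a $\lambda$-dense, $(\eps_1,\eps_2)$-two-ends shading satisfies
\[
\Big|\bigcup_TY(T)\Big|\ge\delta^{C_0\eps_1}\,\delta^b\,\lambda^{1+\frac{n-b}2}\sum_T|T|.
\]
\end{definition}

\begin{conjecture}[Two-ends Furstenberg conjecture \cite{WW}]\label{conj:TE}
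$\TE(0)$ holds.
\end{conjecture}

The reduction in \cite{WW} uses refined decoupling into caps of diameter $R^{-1/2}$. That inequality is false on a surface containing a line, because waves with frequencies on the line can pile up on thin sheets. In $\R^3$ it was recovered in bilinear form by Demeter and Wu \cite{DW} for the hyperbolic paraboloid, and by Guo, Liu and Xi \cite{GLX} for general negatively curved surfaces. Both papers obtain restriction estimates for $p>\frac{22}7$. Their proofs rely on $L^4$ orthogonality and are specific to $\R^3$.

We establish a version of this phenomenon in every dimension, and apply it to the cone, which is ruled by lines. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $0\le b\le n-4$. If $\TE(b)$ holds in $\R^{n+1}$, then \eqref{eq:LS} holds for all $p\ge2+\frac4{2n-2-b}$. In particular, for $n\ge4$, Conjecture \ref{conj:TE} in $\R^{n+1}$ implies Conjecture \ref{conj:LS}.
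\end{theorem}

Thus local smoothing follows from a statement about ordinary tubes, involving neither planks nor oscillation. Known Kakeya estimates already carry us past the barrier $\frac83$.

\begin{theorem}\label{thm:uncond}
The estimate \eqref{eq:LS} holds for $n\ge8$ and $p\ge2+\frac{60}{23n-30}$.
\end{theorem}

For $n\ge31$ this range includes exponents at which the estimate fails on general manifolds.

We now state the decoupling theorem. Let $2\le k<d$ and $\ell=d-k$. We call compact smooth hypersurfaces $\mathcal S_1,\dots,\mathcal S_k\subset\R^d$ \emph{admissible} if, for all $\zeta_j\in\mathcal S_j$, the normals at $\zeta_1,\dots,\zeta_k$ are linearly independent and the second fundamental form of each $\mathcal S_j$ at $\zeta_j$ is definite on the $\ell$-dimensional space
\[
F=T_{\zeta_1}\mathcal S_1\cap\dots\cap T_{\zeta_k}\mathcal S_k.
\]
No curvature is required in other directions. For $d=3$ and $k=2$ this is the good pair condition of \cite{GLX}. Nondegeneracy on $F$ also appears in work on $k$-linear restriction \cite{Bej,Tem}.

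Let $u_j=\sum_\theta u_{j,\theta}$, where $\theta$ runs over an $r^{-1/2}$-separated subset of $\mathcal S_j$. Suppose that $u_{j,\theta}\in L^2$ has Fourier support within $O(r^{-1/2})$ of $\theta$ and within $O(r^{-1})$ of the tangent plane at $\theta$. Let $\Pi_\theta$ be the dual tube, of radius $r^{1/2}$ and length $r$. Fix $N>d$ and define the square function
\[
G_j=\sum_\theta|u_{j,\theta}|^2*W_\theta,\qquad W_\theta(x)=|\Pi_\theta|^{-1}(1+|x|_{\Pi_\theta})^{-N}.
\]

\begin{theorem}\label{thm:dec}
Let $\mathcal S_1,\dots,\mathcal S_k$ be admissible, let $2\le p\le\frac{2(d+k)}{d+k-2}$, and put $\gamma=\frac{\ell(p-2)}4$. For every $\eps>0$ and every union $Y$ of $r^{1/2}$-cubes of a grid,
\[
\int_Y\prod_{j=1}^k|u_j|^{p/k}\lesssim_{\eps,N} r^\eps\prod_{j=1}^k\Big(\|G_j\|_{L^\infty(Y)}^{\frac p2-1}\,\|G_j\|_{L^1(Y)}^{1-\gamma}\,\|G_j\|_{L^1(\R^d)}^{\gamma}\Big)^{1/k}.
\]
The constant is uniform over compact families of admissible tuples.
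\end{theorem}

The range of $p$ is optimal for the class of admissible tuples (Remark \ref{rem:sharp}). Taking $\gamma=1$ on the right would give the usual form of refined decoupling. The factor $\|G_j\|_{L^1(Y)}^{1-\gamma}$ is an extra gain, and Theorem \ref{thm:main} uses all of it.

We should be clear about what is not proved. Conjecture \ref{conj:TE} is an assumption in the last statement of Theorem \ref{thm:main}, and the case $n=3$ is not covered. We obtain no linear restriction estimate for indefinite surfaces in $d\ge4$, where the narrow part involves a continuum of null directions. For $d=3$, Theorem \ref{thm:dec} stops at $p=\frac{10}3$, whereas \cite{DW,GLX} reach $p=4$ by using nonzero Gaussian curvature.

Here is an outline. At each scale we cut a frequency cap into \emph{columns} parallel to $F$. A column is elliptic, so the set where its pieces interfere constructively has little $L^2$ mass. Different columns are orthogonal on planes parallel to $F^\perp$, and on these planes we apply the Loomis--Whitney inequality, as in the iterations of \cite{BCT,Gu}. The two effects are tracked simultaneously by a pruning in the spirit of \cite{GMW}.

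Any three separated sectors of the light cone are admissible. Hence, as in \cite{LV}, passing to a trilinear estimate costs nothing, and it lowers $\ell$ to $n-2$. The saving is exactly what Conjecture \ref{conj:TE} needs. We then run the two-ends induction of \cite{WW,DW,GLX}. A Carleson-type condition lets us remember the initial data on small balls far from $t=0$; compare the wave packet density of \cite{GHLW}. A quadratic change of variables, combined with the projective map of \cite{Tao}, turns this condition into separation of directions.

\subsection*{Statement on AI use} This paper was written by an AI model.

\subsection*{Notation}
For a symmetric convex body $\Pi$, we write $|\cdot|_\Pi$ for its gauge and $\Pi^*$ for its polar. Points of $\R^n$ are written $x=(x',x_n)$. A quantity is \emph{negligible} if it can be made $O(R^{-N_0})$ for any prescribed $N_0$. Constants $C$ in exponents depend only on the dimension and on $C_0$, unless stated otherwise.

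\section{Standard reduction}

Fix $n\ge4$ and $0\le b\le n-4$, and put
\[
p=2+\frac4{2n-2-b},\qquad\alpha=(n-1)\Big(\frac p2-1\Big)\ge1.
\]
By Littlewood--Paley theory, scaling, and interpolation with the fixed-time $L^\infty$ bound, Theorem \ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:local}
Assume $\TE(b)$. If $\hat f$ is supported in $\{\frac12\le|\xi|\le2\}$, then
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[0,R])}^p\lesssim_\eps R^{\alpha+\eps}\|f\|_p^p\qquad(R\ge1,\ \eps>0).
\]
\end{theorem}

We shall rescale sectors of aperture $a$. Set
\[
\phi(\xi)=\phi_a(\xi)=\frac{|\xi'|^2}{\xi_n+\sqrt{\xi_n^2+a^2|\xi'|^2}},\qquad0\le a\le1.
\]
Since $|\xi|=\xi_n+a^2\phi_a(\xi'/a,\xi_n)$, we have
\begin{equation}\label{eq:rescale}
e^{it\sqrt{-\Delta}}f(x)=\big(e^{ia^2t\phi_a(D)}\tilde f\big)(ax',x_n+t),\qquad\text{where }\tilde f(ax',x_n)=f(x).
\end{equation}
We consider $\phi_a$ on $\{\frac18\le\xi_n\le8,\ |\xi'|\le6\xi_n\}$. All constants will be uniform in $a\in[0,1]$.

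\section{Geometry of light rays and transversality}

For $\eta=\xi'/\xi_n$ let $v(\eta)=-\nabla\phi(\eta,1)$ and $V(\eta)=(v(\eta),1)$. A \emph{ray} is a line with direction $V(\eta)$. Let
\[
q(x,t)=|x'|^2+a^2x_n^2-2x_nt,
\]
and write $\langle\cdot,\cdot\rangle$ for the polar form of $q$. We identify $e\in\R^n$ with $(e,0)$. A direct computation gives
\begin{equation}\label{eq:null}
q(V(\eta))=0,\qquad\langle V(\eta),e\rangle=-\frac{e_n+\eta\cdot e'}{\sqrt{1+a^2|\eta|^2}}\quad(e\in\R^n).
\end{equation}

\begin{lemma}\label{lem:adm}
Three pieces of the graph of $\phi$ whose $\eta$-ranges are pairwise disjoint compact sets form an admissible triple in $\R^{n+1}$.
\end{lemma}

\begin{proof}
The normals are the vectors $V(\eta_j)$, up to reflection. The distinct points $v(\eta_j)$ lie on $\{q(v,1)=0\}$, which is an ellipsoid or an elliptic paraboloid. So they are not collinear, and the normals are independent.

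The Hessian of $\phi$ at $\xi_j$ is positive semidefinite with kernel $\R\xi_j$. If $i\ne j$, then $\phi(\xi_j)>\nabla\phi(\xi_i)\cdot\xi_j$. Hence the generator $(\xi_j,\phi(\xi_j))$ is not tangent at $\xi_i$, and does not lie in $F$.
\end{proof}

Let $B$ be a cube of side $r$ with centre $z_B=(x_B,t_B)$, where $t_B\sim R$ and $r/R$ is small. Put $z_0=z_B-(0,C_1r)$ with $C_1$ a large constant, and define, for $z=(x,t)$ and $y\in\R^n$,
\[
\Phi(z)=\frac{t_B}t\Big(\frac{x'-x_B'}r,\frac{q(z-z_0)}{r^2},\frac{t-t_B}r\Big),\qquad
\pi(y)=\Big(\frac{y'-x_B'}{t_B},\frac{q(y-z_0)}{rt_B}\Big).
\]

\begin{lemma}\label{lem:straight}
The map $r\Phi$ is uniformly bi-Lipschitz on $3B$. It sends the ray through $(y,0)$ into a line. The direction of that line is $(\pi(y),-1)$, and $|\pi(y)|\lesssim1$ if the ray meets $3B$.
\end{lemma}

\begin{proof}
Write $\Phi=\frac{t_B}tw$. On $3B$ we have $|\nabla q(z-z_0)|\lesssim r$ and $-\partial_{x_n}q(z-z_0)\sim r$, so $rw$ is bi-Lipschitz. The map $w\mapsto\Phi$ is projective and within $O(r/R)$ of the identity in $C^1$.

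By \eqref{eq:null}, $w$ is affine along a ray, say $w=w_0+tw_1$. Then $\Phi=t_Bw_1+\frac{t_B}tw_0$, and $w_0=\frac{t_B}r(\pi(y),-1)$. If the ray meets $3B$, then $|w_1|\lesssim r^{-1}$ and so $|w_0|\lesssim R/r$.
\end{proof}

\section{Multilinear refined decoupling}

Let $W_{\Pi,N}=|\Pi|^{-1}(1+|\cdot|_\Pi)^{-N}$. We use three standard facts.
\begin{enumerate}
\item[(W1)] If $\mu\ge0$ and $\int(1+|y|_\Pi)^Nd\mu\lesssim1$, then $\mu*W_{\Pi,N}\lesssim W_{\Pi,N}$. In particular, for $G\ge0$, translation by an element of $O(1)\Pi$ changes $G*W_{\Pi,N}$ by a bounded factor.
\item[(W2)] If $\hat g$ is supported in a translate of $O(1)\Pi^*$, then $|g|^2\lesssim|g|^2*W_{\Pi,N}$.
\item[(W3)] Let $\varphi$ be a Schwartz function on a subspace $E$, with $\hat\varphi$ supported in a ball of radius $\rho^{-1}$, and regard $\chi=|\varphi|^2$ as a measure. If the projections to $E$ of the Fourier supports of the $g_i$ have boundedly overlapping $\rho^{-1}$-neighbourhoods, then $|\sum g_i|^2*\chi\lesssim\sum|g_i|^2*\chi$.
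\end{enumerate}

We also use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}, found independently by Du and Zhang. Cover the $O(L^{-2})$-neighbourhood of a bounded piece of the paraboloid in $\R^{\ell+1}$ by boundedly overlapping caps $\theta$ of diameter $O(L^{-1})$. For each $\theta$, tile space by translates $T$ of the dual tube $\Pi_\theta$, with centres $x_T$, and put $\langle x\rangle_T=1+|x-x_T|_{\Pi_\theta}$. Let $g=\sum_{T\in\mathbb T}g_T$, where $\hat g_T$ is supported in $O(1)\theta$ and $|g_T|\lesssim_J\mu\langle x\rangle_T^{-J}$ for all $J$. If $X$ is a union of $L$-cubes, each meeting at most $M\ge1$ of the tubes $L^\delta T$, then
\begin{equation}\label{eq:GIOW}
\int_X|g|^{2+4/\ell}\lesssim_{\eps,\delta}L^\eps M^{2/\ell}\mu^{2+4/\ell}\sum_{T\in\mathbb T}|T|.
\end{equation}
The following consequence is a variant of the weighted inequality of Carbery, Iliopoulou and Wang \cite{CIW}.

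\begin{lemma}\label{lem:single}
Let $g=\sum g_\theta$ with $\hat g_\theta$ supported in $\theta$, and let $G=\sum|g_\theta|^2*W_{\Pi_\theta,N}$. For all $\beta>0$,
\[
\int_{\{|g|^2\ge\beta G\}}|g|^2\lesssim_{\eps,N}L^\eps\beta^{-2/\ell}\sum_\theta\|g_\theta\|_2^2.
\]
\end{lemma}

\begin{proof}
By Plancherel we may take $\beta\ge1$ and $L$ large. Split $g_\theta=\sum_Tg_T$ with a Schwartz partition of unity whose Fourier transforms are supported in $\Pi_\theta^*$. Put $\mu_T^2=|g_\theta|^2*W_{\Pi_\theta,N}(x_T)$. By (W1) and (W2),
\[
|g_T|\lesssim_J\mu_T\langle x\rangle_T^{-J},\qquad\sum_T\mu_T^2|T|\lesssim\sum_\theta\|g_\theta\|_2^2,\qquad\sum_T\mu_T^2\langle x\rangle_T^{-N-\ell-2}\lesssim G(x).
\]
Suppose $|g(x)|^2\ge\beta G(x)>0$. The packets with $x\notin L^\delta T$, and those for which $\mu_TG(x)^{-1/2}$ lies outside $[L^{-10\ell},L]$, contribute $O(L^{-1})G(x)^{1/2}$ in absolute value. Hence for some dyadic $\mu$ the function $g^\mu=\sum_{\mu\le\mu_T<2\mu}g_T$ satisfies $|g^\mu(x)|\gtrsim|g(x)|/\log L$. Moreover the $L$-cube containing $x$ meets $\sim M\ge1$ of its tubes $L^\delta T$, with $M$ dyadic.

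Now $M\mu^2\lesssim L^{C\delta}G(x)$, with $C$ depending on $N$. Therefore
\[
|g(x)|^2\lesssim L^{C\delta}(\beta M\mu^2)^{-2/\ell}|g^\mu(x)|^{2+4/\ell}.
\]
By \eqref{eq:GIOW}, the points with given $(\mu,M)$ contribute $\lesssim L^{\eps+C\delta}\beta^{-2/\ell}\sum_{\mu_T\sim\mu}\mu_T^2|T|$. Sum over $\mu$ and the $O(\log L)$ values of $M$, and take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
\textbf{Step 1: Normalization.}
Fix a large integer $m$. We may assume $r=L^{2m}$ with $L$ a large integer. Constants may depend on $m$. Splitting each $u_j$ into $L^{O(1)}$ pieces costs $r^{O(1/m)}$ and does not increase $G_j$. So we may assume that the points $\theta$ of $u_j$ lie in a ball of radius $cL^{-2}$ on $\mathcal S_j$.

Write $\sigma_j=\|G_j\|_{L^\infty(Y)}$, $m_j=\int_YG_j$ and $M_j=\int G_j$, and put
\[
\mathcal P=\prod_j\big(\sigma_j^{1/(k-1)}m_j\big)^{1/k},\qquad\vartheta=\frac{(k-1)(p-2)}2.
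\]
The hypothesis on $p$ says that $\vartheta+\gamma\le1$. We will show for each $i$ that
\begin{equation}\label{eq:asym}
\int_Y|u_i|^{2(1-\vartheta)}\prod_j|u_j|^{\frac{2\vartheta}{k-1}}\lesssim r^\eps\,\mathcal P^\vartheta\,m_i^{1-\vartheta-\gamma}M_i^\gamma.
\end{equation}
The geometric mean of these $k$ integrands is $\prod|u_j|^{p/k}$, so H\"older's inequality then gives the theorem.

Take $i=1$. After modulations and a bounded linear change of variables, $\mathcal S_j$ is a graph $\zeta_j=h_j$ over $\{\zeta_j=0\}$, with $h_j(0)=0$ and $\nabla h_j(0)=0$. Write the variables of $h_1$ as $\xi=(\xi',\xi'')\in\R^{k-1}\times\R^\ell$; then $F$ is the $\xi''$-space. Completing the square in $\xi''$ preserves the hyperplanes $\{\zeta_j=0\}$. By definiteness we may therefore assume
\begin{equation}\label{eq:normal}
h_1(\xi)=|\xi''|^2+q_1(\xi')+O(|\xi|^3),
\end{equation}
with $q_1$ a quadratic form.

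For $2\le s\le m$ put $\rho=L^s$. The caps of level $s$ are the cubes $\tau$ of side $\rho^{-1}$ that partition the $L^{-2}$-cube centred at $0$ in the domain of $h_j$. Let $\xi_\tau$ be the centre of $\tau$. Let $\Pi_\tau$ be the tube of radius $\rho$ and length $\rho^2$ normal to $\mathcal S_j$ above $\xi_\tau$. Put $W_\tau=W_{\Pi_\tau,N_s}$ with $N_s=N+(m-s)(d+1)$. By (W1), $W_\tau*W_{\tau'}\lesssim W_{\tau'}$ for each child $\tau'$ of $\tau$.

A function is \emph{adapted to $\tau$} if its Fourier support lies in
\[
\{|\xi-\xi_\tau|\le C_2\rho^{-1},\ |\zeta_j-h_j(\xi)|\le C_2\rho^{-2}\},
\]
where $C_2$ is a large constant. Let $u_{j,\tau}$ be the sum of the $u_{j,\theta}$ with $\theta$ above $\tau$. It is adapted to $\tau$.

\medskip
\textbf{Step 2: Pruning $u_1$.}
For each sequence $\boldsymbol\beta=(\beta_2,\dots,\beta_{m-1})$ of dyadic numbers $\beta_s\ge1$, we construct functions $g_\tau$ adapted to $\tau$, by downward induction on the level. At level $m$ put $g_\tau=u_{1,\tau}$.

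Let $\tau$ have level $s<m$. A \emph{column} $\omega\subset\tau$ is the set of the $L^\ell$ children of $\tau$ with a given $\xi'$-projection. Put
\[
g_\omega=\sum_{\tau'\in\omega}g_{\tau'},\qquad G_\omega=\sum_{\tau'\in\omega}|g_{\tau'}|^2*W_{\tau'}.
\]
Define $X_1=\{|g_\omega|^2\le G_\omega\}$, and $X_\beta=\{\frac\beta2G_\omega<|g_\omega|^2\le\beta G_\omega\}$ for dyadic $\beta\ge2$. By (W2), $X_\beta$ is empty unless $\beta\lesssim L^\ell$.

Let $\xi_\omega$ be the centre of the column, and use the coordinates
\[
\eta=\rho(\xi-\xi_\omega),\qquad\eta_0=\rho^2\big(\zeta_1-h_1(\xi_\omega)-\nabla h_1(\xi_\omega)\cdot(\xi-\xi_\omega)\big).
\]
The Hessian of $h_1$ varies by $O(L^{-2})$ on our patch. So by \eqref{eq:normal}, $\hat g_\omega$ is supported where $|\eta'|\lesssim L^{-1}$ and $\eta_0=|\eta''|^2+O(L^{-2})$. Freeze the variables dual to $\eta'$. On each such slice the $g_{\tau'}$ are as in Lemma \ref{lem:single}. If the weights there have order at least $N_{s+1}+\ell+2$, then (W2) and (W1) show that the square function of the slice is $\lesssim G_\omega$. Integrating over slices,
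\begin{equation}\label{eq:col}
\int_{X_\beta}|g_\omega|^2\lesssim L^\eps\beta^{-2/\ell}\sum_{\tau'\in\omega}\|g_{\tau'}\|_2^2.
\end{equation}

The box $\{|\eta_0|\le\ell^2+1,\ |\eta'|\le C_2L^{-1},\ |\eta''|\le\ell\}$ contains the support of $\hat g_\omega$. Let $\hat\kappa_\omega$ be a smooth bump equal to $1$ on this box and supported in its double. Define
\[
\tilde g_\omega=\kappa_\omega*(g_\omega\mathbf 1_{X_{\beta_s}}),\qquad g_\tau=\sum_{\omega\subset\tau}\tilde g_\omega.
\]
Then $g_\tau$ is adapted to $\tau$, provided $C_2$ is large in terms of $d$. The Fourier supports of the $\tilde g_\omega$ have $\xi'$-projections in boundedly overlapping balls of radius $O((L\rho)^{-1})$. The dual of the box lies in $O(1)\Pi_{\tau'}$ for every $\tau'\in\omega$, so (W1) applies to the measure $|\kappa_\omega|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:pointwise}
|\tilde g_\omega|^2\lesssim|g_\omega|^2*|\kappa_\omega|\qquad\text{and}\qquad|\tilde g_\omega|^2\lesssim\beta_sG_\omega.
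\end{equation}

Let $g^{\boldsymbol\beta}$ be the function obtained at level $2$, and put $\beta=\prod_s\beta_s$. Summing $\tilde g_\omega$ over $\beta_s$ returns $g_\omega$. Hence $u_1=\sum_{\boldsymbol\beta}g^{\boldsymbol\beta}$, with $O((\log r)^m)$ nonzero terms. By \eqref{eq:col} and Plancherel,
\begin{equation}\label{eq:mass}
\|g^{\boldsymbol\beta}\|_2^2\lesssim r^\eps\beta^{-2/\ell}M_1.
\end{equation}

\medskip
\textbf{Step 3: Passing from one scale to the next.}
Summing over caps of level $s$, put
\[
G_1^s=\sum_\tau|g_\tau|^2*W_\tau,\qquad G_j^s=\sum_\tau|u_{j,\tau}|^2*W_\tau\quad(j\ge2).
\]
Let $Q$ be a cube of side $L\rho$. By (W1), each $G_j^{s+1}$ is constant on $Q$ up to a bounded factor; we denote its size there by $G_j^{s+1}(Q)$. Let $\chi$ be a bump as in (W3), normalized at scale $L\rho$.

First take $E=\R^d$. For $j\ge2$, (W3), (W2) and (W1) give
\[
|u_{j,\tau}|^2*\chi\lesssim\sum_{\tau'\subset\tau}|u_{j,\tau'}|^2*W_{\tau'}.
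\]
The same holds for $g_\tau$: use (W3) for the columns, then the first bound in \eqref{eq:pointwise}, then (W3) inside each column. Convolving with $W_\tau$ and summing,
\begin{equation}\label{eq:avg}
\operatorname{avg}_QG_j^s\lesssim G_j^{s+1}(Q)\qquad(1\le j\le k).
\end{equation}

Next take $E=\R^k\times\{0\}$. The columns are still orthogonal in the sense of (W3). The second bound in \eqref{eq:pointwise} gives $|g_\tau|^2*\chi\lesssim\beta_s\sum_\omega G_\omega$. So for every slice $Q_y=Q\cap(\R^k\times\{y\})$,
\begin{equation}\label{eq:slice}
\operatorname{avg}_{Q_y}G_1^s\lesssim\beta_s\,G_1^{s+1}(Q).
\end{equation}

Since $\rho\ge L^2$ and $|\nabla h_j|\lesssim L^{-2}$, we have $L\rho e_j\in O(1)\Pi_\tau$. Thus $G_j^s$ is comparable on $Q$ to a function independent of $x_j$. The Loomis--Whitney inequality in $\R^k$ gives
\[
\operatorname{avg}_{Q_y}\prod_j(G_j^s)^{\frac1{k-1}}\lesssim\prod_j\big(\operatorname{avg}_{Q_y}G_j^s\big)^{\frac1{k-1}}.
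\]
Use \eqref{eq:slice} for $j=1$. Then average in $y$, applying H\"older's inequality and \eqref{eq:avg} to the other $k-1$ factors. We obtain
\begin{equation}\label{eq:step}
\operatorname{avg}_Q\prod_j(G_j^s)^{\frac1{k-1}}\lesssim\beta_s^{\frac1{k-1}}\prod_jG_j^{s+1}(Q)^{\frac1{k-1}}.
\end{equation}

\medskip
\textbf{Step 4: Conclusion.}
By (W2), $|g^{\boldsymbol\beta}|^2\lesssim G_1^2$ and $|u_j|^2\lesssim G_j^2$ for $j\ge2$, where the superscript denotes level $2$. Also $G_j^m\lesssim G_j$, and $G_j$ is essentially constant on $r^{1/2}$-cubes. Iterating \eqref{eq:avg} and \eqref{eq:step} on these cubes gives $\int_Y|g^{\boldsymbol\beta}|^2\lesssim m_1$ and
\[
\int_Y\Big(|g^{\boldsymbol\beta}|\prod_{j\ge2}|u_j|\Big)^{\frac2{k-1}}\lesssim\beta^{\frac1{k-1}}\int_Y\prod_jG_j^{\frac1{k-1}}\le\beta^{\frac1{k-1}}\mathcal P.
\]
By H\"older's inequality and \eqref{eq:mass}, the left side of \eqref{eq:asym}, with $g^{\boldsymbol\beta}$ in place of $u_1$, is
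\[
\lesssim r^\eps\big(\beta^{\frac1{k-1}}\mathcal P\big)^\vartheta\min\big(m_1,\beta^{-2/\ell}M_1\big)^{1-\vartheta}
\le r^\eps\beta^{\frac\vartheta{k-1}-\frac{2\gamma}\ell}\,\mathcal P^\vartheta m_1^{1-\vartheta-\gamma}M_1^\gamma.
\]
The exponent of $\beta$ is zero. Summing over $\boldsymbol\beta$ proves \eqref{eq:asym}.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:dec} implies square root cancellation in $L^p$, on balls of radius $r$, for geometric means of exponential sums with $r^{-1/2}$-separated frequencies. For example, this applies to two small timelike separated caps on a paraboloid of Lorentzian signature in any dimension.

The range is optimal. Take the graphs of $v_j\cdot\xi'+|\xi''|^2$ near $\xi=0$, where the $v_j$ are $0,e_1,\dots,e_{k-1}$. Let $r^{1/4}$ be an integer, and use the $Z\sim r^{(k-1)/2+\ell/4}$ frequencies $\xi\in r^{-1/2}\Z^{k-1}\times r^{-1/4}\Z^\ell$, with unit coefficients. All $k$ sums have size $\sim Z$ on a common set of density $\sim(r^{1/2}Z)^{-1}$. This forces $Z^{p/2-1}\lesssim r^{1/2+\eps}$, which is $p\le\frac{2(d+k)}{d+k-2}$.
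\end{remark}

\section{Local smoothing estimates}

\subsection{Wave packet decomposition and incidence geometry}

Fix a small $\eps_1>0$, and let $I$ be least with $(1-\eps_1)^I\le\eps_1$. For $0\le i\le I$ put
\[
r_i=R^{(1-\eps_1)^i},\qquad D_i=R^{3^{i-I}\eps_1^4}.
\]
We take $R$ large and round side lengths to powers of $2$. A cube of \emph{level $i$} is a cube $B\subset\R^n\times[R,2R]$ of side $r=r_i$, with centre $(x_B,t_B)$. We write $D=D_i$.

Choose bumps $\chi_i$ supported in $[\frac18,8]$, with $\chi_0=1$ on $[\frac15,3]$ and $\chi_{i+1}=1$ on the support of $\chi_i$. Choose a bump $\psi_0$ with $\sum_{m\in\Z^{n-1}}\psi_0(\cdot-m)^2=1$. A \emph{plank} is a pair $P=(\eta_P,x_P)$, where $\eta_P\in r^{-1/2}\Z^{n-1}$, $x_P'\in cr^{1/2}\Z^{n-1}$ and $x_{P,n}+\eta_P\cdot x_P'\in c\Z$. Put
\[
\hat\varphi_P(\xi)=c'r^{\frac{n-1}4}\psi_0\big(r^{1/2}(\xi'/\xi_n-\eta_P)\big)\chi_i(\xi_n)e^{-ix_P\cdot\xi},\qquad u_P(\cdot,t)=e^{i(t-t_B)\phi(D)}\varphi_P.
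\]
By Fourier series, $g=\sum_P(g,\varphi_P)\varphi_P$ whenever $\chi_i(\xi_n)=1$ on the support of $\hat g$. The $\varphi_P$ satisfy Bessel's inequality and its dual.

Write $v_P=v(\eta_P)$, $V_P=V(\eta_P)$ and $z_P=(x_P,t_B)$. The ray $\Gamma_P=z_P+\R V_P$ meets $\{t=0\}$ at $y_P=x_P-t_Bv_P$. Integration by parts gives, for all $J$,
\begin{equation}\label{eq:plank}
|u_P(x,t)|\lesssim_J\big(1+|x-x_P-(t-t_B)v_P|_P\big)^{-J}\qquad(|t-t_B|\lesssim r),
\end{equation}
where $|e|_P=r^{-1/2}|e'|+|e_n+\eta_P\cdot e'|$. We keep only planks with $|x_P-x_B|\lesssim r$, since the others are negligible on $B$. Re-expanding at the next level enlarges the $\eta$-support by $o(1)$, which is harmless.

Define the \emph{shadow} of $P$ by
\[
\Omega_P=\big\{y\in\R^n:\ |y-y_P|\le DRr^{-1/2},\ |q(z_P-y)|\le DR\big\}.
\]
On the ball in this definition, $|\partial_{y_n}q(z_P-y)|\sim R$ by \eqref{eq:null}. Hence $1\lesssim|\Omega_P|\lesssim D^nR^{n-1}$. We call coefficients $(c_P)$ \emph{$H$-controlled} if
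\[
\sum_{P:\ \Omega_P\subset\Omega}|c_P|^2\lesssim H^2|\Omega|\qquad\text{for every measurable }\Omega\subset\R^n.
\]
Subfamilies inherit this property. We always have $R^{-O(1)}\le H\le R^{O(1)}$.

\begin{lemma}\label{lem:shadow}
\begin{enumerate}
\item Let $|f|\le H$, and let $\psi$ be a fixed smooth multiplier supported in $\{\frac15\le\xi_n\le3,\ |\xi'|\le5\xi_n\}$. The coefficients of $e^{it\phi(D)}\psi(D)f$ on a cube of level $0$ are $H$-controlled, and $\sum|c_P|^2\lesssim\|f\|_2^2$.
\item Let $u=\sum c_Pu_P$ be $H$-controlled on a cube $B$ of level $i$, and let $B'\subset B$ have level $i+1$. The coefficients $c_{P'}$ of $u$ on $B'$ are $H$-controlled, and $\sum|c_{P'}|^2\lesssim\sum|c_P|^2$.
\item Let $(c_P)$ be $H$-controlled at level $i\ge1$, and put $\delta=Dr^{-1/2}$. The planks with $\pi(y_P)$ in a given $\delta$-ball satisfy $\sum|c_P|^2\lesssim H^2R^{n-1}r\delta^n$.
\end{enumerate}
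\end{lemma}

\begin{proof}
For $y\in\R^n$ put $g=y_P-y$. Then $z_P-y=t_BV_P+g$, so
\begin{equation}\label{eq:qexp}
q(z_P-y)=2t_B\langle V_P,g\rangle+q(g).
\end{equation}

(1) We have $c_P=(f,\bar\psi(D)u_P(\cdot,0))$. As in \eqref{eq:plank}, the second function is negligible outside $\{|g|_P\le D^{1/3}\}$. This set lies in $\Omega_P$ by \eqref{eq:null} and \eqref{eq:qexp}. So if $\Omega_P\subset\Omega$, we may replace $f$ by $f\mathbf 1_\Omega$ and apply Bessel's inequality. The errors are absorbed because $|\Omega|\gtrsim1$.

(2) Put $s=t_{B'}-t_B$ and $e=x_{P'}-x_P-sv_P$. The product $(u_P(\cdot,t_{B'}),\varphi_{P'})$ vanishes unless $|\eta_P-\eta_{P'}|\lesssim r_{i+1}^{-1/2}$. In that case $|\cdot|_P\lesssim|\cdot|_{P'}$, so by \eqref{eq:plank} the product is negligible unless $|e|_P\lesssim D$. We claim that these two conditions imply $\Omega_P\subset\Omega_{P'}$. Given this, Bessel's inequality and its dual bound the sum over $\Omega_{P'}\subset\Omega$ by the sum over $\Omega_P\subset\Omega$, up to a negligible error.

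Let $y\in\Omega_P$. Then $|g|\le DRr^{-1/2}$, and \eqref{eq:qexp} gives $|\langle V_P,g\rangle|\lesssim D^2R/r$. Also $|e|\lesssim Dr^{1/2}$ and $|\langle V_P,e\rangle|\lesssim D$. Since $z_{P'}-y=t_{B'}V_P+g+e$,
\[
q(z_{P'}-y)=q(z_P-y)+2s\langle V_P,g\rangle+2t_{B'}\langle V_P,e\rangle+2\langle g,e\rangle+q(e)=O(D^2R).
\]
Moreover $y_{P'}-y=g+e+t_{B'}(v_P-v_{P'})=O(DRr_{i+1}^{-1/2})$. As $D_{i+1}=D^3$, the claim follows.

(3) Let $y\in\Omega_P$, so that $|g|\le R\delta$. By \eqref{eq:qexp},
\[
q(z_0-y)-q(z_0-y_P)=q(z_P-y)+2\langle z_0-z_P,g\rangle=O(rR\delta).
\]
Thus $|\pi(y)-\pi(y_P)|\lesssim\delta$. Also $z_0-y=t_BV_P+o(R)$, so $|\partial_{y_n}q(z_0-y)|\gtrsim R$. Hence all the shadows in question lie in a set on which $y'$ is confined to a ball of radius $O(R\delta)$, and $y_n$, for fixed $y'$, to $O(1)$ intervals of length $O(r\delta)$. This set has measure $O(R^{n-1}r\delta^n)$.
\end{proof}

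The next lemma is the incidence input for Theorem \ref{thm:uncond}.

\begin{lemma}\label{lem:KT}
$\TE(7n/15)$ holds in $\R^{n+1}$.
\end{lemma}

\begin{proof}
Let $E=\bigcup Y(T)$ and $m=\sum|T|\lesssim1$. Katz and Tao \cite{KT} proved the Kakeya maximal estimate $\|f^*_\delta\|_{L^P(S^{d-1})}\lesssim_\eps\delta^{1-d/P-\eps}\|f\|_P$ for $P=\frac{4d+3}7$. With $d=n+1$ and $f=\mathbf 1_E$, it gives
\[
|E|\gtrsim\delta^{\eps_1}\lambda^{1+4n/7}\delta^{3n/7}m.
\]

Next we use the bush argument \cite{Bou}. Some point lies in $\mu\ge\lambda m/|E|$ shadings. By the two-ends condition, half of each of these shadings is at distance $\gtrsim\delta^{\eps_1}$ from the point. There the tubes overlap $O(\delta^{-n\eps_1})$ times. So $|E|\gtrsim\delta^{n\eps_1}\mu\lambda\delta^n$, and therefore
\[
|E|\gtrsim\delta^{n\eps_1}\lambda\delta^{n/2}m.
\]
The geometric mean with weights $\frac7{15}$ and $\frac8{15}$ is $|E|\gtrsim\delta^{n\eps_1}\lambda^{1+4n/15}\delta^{7n/15}m$.
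\end{proof}

\subsection{Broad and narrow reduction}

Let $K$ be a large constant. Take a smooth partition of unity $\{\psi_\tau\}$ on $\{\frac14\le\xi_n\le2,\ |\xi'|\le2\xi_n\}$, into $O(K^{n-1})$ sectors of $\eta$-width $\sim K^{-1}$. Interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{eq:sumcaps}
\sum_\tau\|\psi_\tau(D)f\|_p^p\le C\|f\|_p^p,
\end{equation}
with $C$ independent of $K$.

For functions $\{u_\tau\}$, let $\Br_A\{u_\tau\}(z)$ be the $A$-th largest of the numbers $|u_\tau(z)|$. This is a version of the broad function used in \cite{BG,DW,GLX}. Clearly
\begin{gather}
\Big|\sum_\tau u_\tau\Big|\le A\max_\tau|u_\tau|+CK^{n-1}\Br_A\{u_\tau\},\label{eq:BN}\\
\Br_{2A}\{u_\tau+u_\tau'\}\le\Br_A\{u_\tau\}+\Br_A\{u_\tau'\}.\label{eq:tri}
\end{gather}
There is $A_*=A_*(n)$ such that any $A_*$ sectors include three that are pairwise $K^{-1}$-separated. Hence
\begin{equation}\label{eq:three}
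\Br_{A}\{u_\tau\}\le\max_{\tau_1,\tau_2,\tau_3\text{ separated}}|u_{\tau_1}u_{\tau_2}u_{\tau_3}|^{1/3}\qquad(A\ge A_*).
\end{equation}

\subsection{The estimate for the broad part}

\begin{prop}\label{prop:broad}
Assume $\TE(b)$. For each $\eps>0$ there is $A$, independent of $K$, such that for all $R\ge1$,
\[
\int_{\R^n\times[R,2R]}\Br_A\{e^{it\phi(D)}\psi_\tau(D)f\}^p\lesssim_{\eps,K}R^{\alpha+\eps}\|f\|_p^p.
\]
\end{prop}

\begin{proof}
Take $\eps_1=c\eps$, with $c$ depending only on $n$ and $C_0$. Put $A_i=2^{I-i}A_*$ and $A=A_0$.

The kernel decays rapidly for $|x|\ge CR$. So we may assume that $f$ is supported in a ball of radius $O(R)$ with $\|f\|_p=1$, and integrate over one cube of level $0$. Split $f$ into $O(\log R)$ pieces on which $|f|\sim H$, plus a part with negligible $L^1$ norm. Choosing one piece for each $\tau$ costs a factor $(\log R)^{O_K(1)}$. By Lemma \ref{lem:shadow}(1), we are reduced to sums $u_\tau=\sum_Pc_{\tau,P}u_P$ that are $H_\tau$-controlled and satisfy
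\[
\mathcal M:=\sum_\tau H_\tau^{p-2}\sum_P|c_{\tau,P}|^2\lesssim1.
\]

We claim that for $1\le i\le I$, every cube $B$ of level $i$, and all $H_\tau$-controlled sums $u_\tau$ on $B$, up to a negligible error,
\begin{equation}\label{eq:claim}
\int_B\Br_{A_i}\{u_\tau\}^p\lesssim(\log R)^{I-i}r_i^{\eps_1}R^{\alpha+C_*\eps_1}\mathcal M.
\end{equation}
Here $C_*$ depends only on $n$ and $C_0$, and $\mathcal M$ is formed from the coefficients on $B$. The proposition follows from the case $i=1$ and Lemma \ref{lem:shadow}(2), since a cube of level $0$ is a union of $R^{(n+1)\eps_1}$ cubes of level $1$.

Let $i=I$. There are at most $R^{C\eps_1}$ planks, and $|c_{\tau,P}|^2\lesssim H_\tau^2D^nR^{n-1}$ for each. So $\|u_\tau\|_\infty^{p-2}\lesssim H_\tau^{p-2}R^{\alpha+C\eps_1}$. Since $\int_B|u_\tau|^2\lesssim r_I\sum_P|c_{\tau,P}|^2$, we get \eqref{eq:claim}.

Now let $1\le i<I$, and assume \eqref{eq:claim} for $i+1$. Write $r=r_i$ and $\delta=Dr^{-1/2}$, so that $r^{-1/2}\le\delta\le r^{-1/3}$.

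\medskip
\textbf{Step 1: Two-ends decomposition.}
Tile $B$ by cubes $B'$ of level $i+1$, and tile these by cubes $Q$ of side $\delta r$. At the cost of a factor $\log R$ and a negligible error, we restrict to a set $Y$ of cubes $Q$ on which the integrals $\int_Q\Br_{A_i}\{u_\tau\}^p$ are comparable. Say that $P$ is \emph{incident} to $Q$ if $\Gamma_P$ meets $3Q$. Other planks are negligible on $Q$.

Let $N(P,B')$ be the number of cubes of $Y$ in $B'$ incident to $P$. Put $J=\lceil r^{\eps_1^2}\rceil$. Write $P\sim B'$ if $N(P,B')\ge1$ and at most $J$ cubes $B''$ satisfy $N(P,B'')\ge N(P,B')$. Each plank is related to at most $J$ cubes.

For dyadic $\nu\ge1$, let $\mathbb P(B',\nu)$ be the set of $P\not\sim B'$ with $\nu\le N(P,B')<2\nu$. On the cubes of $Y$ in $B'$ we have, up to a negligible error,
\[
u_\tau=u_\tau^{\sim B'}+\sum_\nu u_\tau^{B',\nu},
\]
where the superscripts indicate which planks are kept.

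\medskip
\textbf{Step 2: Multiplicity of the two-ends planks.}
Fix $(\tau,B',\nu)$. Put $\lambda=\nu\delta$ and
\[
\mathcal E=\sum_{P\in\mathbb P(B',\nu)}|c_{\tau,P}|^2,\qquad
\mathcal E(Q)=\sum_{\substack{P\in\mathbb P(B',\nu)\\P\text{ incident to }Q}}|c_{\tau,P}|^2,\qquad
\Lambda=H_\tau^2R^{n-1}r\delta^n.
\]
By Lemmas \ref{lem:shadow}(3) and \ref{lem:straight}, there are $\gtrsim\mathcal E/\Lambda$ planks in $\mathbb P(B',\nu)$ whose lines $\Phi(\Gamma_P)$ have $\delta$-separated directions.

For each of these planks choose $J$ cubes $B''$ with $N(P,B'')\ge\nu$, and $\nu$ incident cubes $Q\in Y$ in each $B''$. Shade the $\delta$-tube around $\Phi(\Gamma_P)$ with one $\delta$-ball for each chosen $Q$, centred on $\Phi(\Gamma_P\cap3Q)$. Since $r\Phi$ is bi-Lipschitz, this shading has density $\gtrsim\lambda$, and the union of all the shadings has measure $\lesssim\delta^{n+1}\#Y$.

A subtube of length $\delta^{3\eps_1}\le r^{-\eps_1}$ sees only $O(1)$ of the cubes $B''$. So it carries a fraction $O(1/J)\le\delta^{\eps_1^2}$ of the shading. After a dilation by a constant, $\TE(b)$ applies and gives
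\[
\delta^{n+1}\#Y\gtrsim R^{-C\eps_1}\delta^b\lambda^{1+\frac{n-b}2}\delta^n\mathcal E/\Lambda.
\]
On the other hand,
\begin{equation}\label{eq:double}
\sum_{Q\in Y,\ Q\subset B'}\mathcal E(Q)\le2\nu\mathcal E=2\lambda\mathcal E/\delta.
\end{equation}
There are at most $R^{C\eps_1}$ triples $(\tau,B',\nu)$. By Chebyshev's inequality, there is $Y'\subset Y$ with $\#Y'\ge\frac12\#Y$ such that, for every triple and every $Q\in Y'$ in $B'$,
\begin{equation}\label{eq:mult}
\mathcal E(Q)\le R^{C\eps_1}\delta^{-b}\lambda^{-\frac{n-b}2}\Lambda.
\end{equation}
By the choice of $Y$, it suffices to integrate over $Y'$. We apply \eqref{eq:tri} and treat the two terms separately.

\medskip
\textbf{Step 3: The related planks.}
By Lemma \ref{lem:shadow}(2), the induction hypothesis applies to $\{u_\tau^{\sim B'}\}$ on each $B'$. The corresponding quantities $\mathcal M$ sum to $O(J\mathcal M)$. Since $Jr_{i+1}^{\eps_1}\lesssim r^{\eps_1}$, this contribution is acceptable in \eqref{eq:claim}.

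\medskip
\textbf{Step 4: The two-ends planks.}
By \eqref{eq:three}, at the cost of a factor $R^{C\eps_1}$, it remains to prove
\begin{equation}\label{eq:goal}
\int_{Y'\cap B'}\prod_{j=1}^3|u_{\tau_j}^{B',\nu_j}|^{p/3}\lesssim R^{\alpha+C\eps_1}\mathcal M
\end{equation}
for fixed $B'$, fixed $\nu_j$ and separated $\tau_j$.

Let $u=u_\tau^{B',\nu}$ be one of the factors. Take a Schwartz function $\chi$ with compact Fourier support and $|\chi|\ge1$ on $[-1,1]$. Take a smooth partition of unity $\{\psi_\theta\}$ into $r^{-1/2}$-cubes of $\R^n$. The functions
\[
u_\theta=\chi\big((t-t_B)/r\big)\psi_\theta(D)u
\]
are as in Theorem \ref{thm:dec}. Let $G$ be their square function. By Plancherel, $\int G\lesssim r\mathcal E$.

We bound $G$ on a cube $Q\subset B'$. The contribution of $P$ to $u_\theta$ vanishes unless $V_P$ makes an angle $O(r^{-1/2})$ with the axis of $\Pi_\theta$. By integration by parts it is
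\[
O_{J'}\big((1+|t-t_B|/r+r^{-1/2}\dist(z,\Gamma_P))^{-J'}\big)|c_{\tau,P}|
\]
for every $J'$. If $P$ is not incident to $Q$, then $\dist(Q,\Gamma_P)\ge Dr^{1/2}$. Taking the order $N$ of the weights large, such planks make a negligible contribution to $G$ on $Q$. For the incident planks we use $\|W_\theta\|_\infty\lesssim r^{-1-n/2}$ and Plancherel. Thus $G\lesssim r^{-n/2}\mathcal E(Q)$ on $Q$, up to a negligible error. By \eqref{eq:mult} and \eqref{eq:double},
\[
\|G\|_{L^\infty(Y'\cap B')}\lesssim R^{C\eps_1}H_\tau^2(R/r)^{n-1}r^{b/2}\lambda^{-\frac{n-b}2},\qquad
\|G\|_{L^1(Y'\cap B')}\lesssim R^{C\eps_1}\lambda r\mathcal E.
\]

By Lemma \ref{lem:adm} we may apply Theorem \ref{thm:dec} with $d=n+1$, $k=3$ and $\ell=n-2$. Its condition $p\le2+\frac4{n+2}$ is exactly $b\le n-4$. Write $\frac p2-1=\frac1\kappa$, so that
\[
\kappa=n-1-\frac b2,\qquad\alpha=\frac{n-1}\kappa,\qquad1-\gamma=1-\frac{n-2}{2\kappa}=\frac{n-b}{2\kappa}.
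\]
Each of the three brackets in Theorem \ref{thm:dec} is at most
\[
R^{C\eps_1}\Big(H_\tau^2(R/r)^{n-1}r^{b/2}\lambda^{-\frac{n-b}2}\Big)^{1/\kappa}\lambda^{1-\gamma}r\mathcal E
=R^{\alpha+C\eps_1}H_\tau^{p-2}\mathcal E,
\]
because the powers of $\lambda$ and of $r$ both cancel. Since $H_\tau^{p-2}\mathcal E\le\mathcal M$, this proves \eqref{eq:goal} and closes the induction.
\end{proof}

\subsection{The proof of Theorems \ref{thm:local} and \ref{thm:uncond}}

Fix $R$ and $\eps$. For $a\le\frac1{10}$, let $\mathcal B(a)$ be the best constant in
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[0,R])}^p\le\mathcal B(a)\|f\|_p^p,
\]
where $\hat f$ is supported in the intersection of $\{\frac12\le|\xi|\le2\}$ with a sector of aperture $a$. If $a\le R^{-1/2}$, the propagator on such a sector has a kernel with bounded $L^1$ norm. So $\mathcal B(a)\lesssim R$.

Suppose $a>R^{-1/2}$. Rotate the sector to the $\xi_n$-axis, rescale by \eqref{eq:rescale}, and apply \eqref{eq:BN} with $A$ from Proposition \ref{prop:broad}. In the original variables each $\psi_\tau$ lives in a sector of aperture $Ca/K$. So by \eqref{eq:sumcaps} the narrow term contributes $CA^p\mathcal B(Ca/K)$.

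For the broad term, the rescaled time interval is $[0,a^2R]$. The part $[0,1]$ is trivial, and we apply Proposition \ref{prop:broad} on dyadic intervals covering the rest. With the Jacobian, the contribution is $C_{\eps,K}a^{-2}(a^2R)^{\alpha+\eps}$. Since $\alpha\ge1$,
\[
\mathcal B(a)\le CA^p\,\mathcal B(Ca/K)+C_{\eps,K}R^{\alpha+\eps}.
\]
The constants $C$ and $A$ do not depend on $K$. Choose $K$ large and iterate $O(\log R/\log K)$ times. This gives $\mathcal B(\frac1{10})\lesssim_\eps R^{\alpha+2\eps}$, which proves Theorem \ref{thm:local} and hence Theorem \ref{thm:main}.

Finally, $b=7n/15$ satisfies $b\le n-4$ for $n\ge8$, and $2+\frac4{2n-2-b}=2+\frac{60}{23n-30}$. Theorem \ref{thm:uncond} therefore follows from Lemma \ref{lem:KT} and Theorem \ref{thm:main}. \qed

\end{document}
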